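# R-matrix presentations of all finite W-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a finite presentation of the finite W-algebra $U(\mathfrak g,e)$ for every complex simple Lie algebra $\mathfrak g$ and every nilpotent element $e$. It consists of four matrix equations, of the same form in all types. For orthogonal and symplectic $\mathfrak g$ and arbitrary $e$ we also give a presentation of Yangian type, by one exchange relation and one symmetry relation for a polynomial matrix whose size is the number of Jordan blocks of $e$.

## 1. Introduction

### Previous results

Following Ragoucy and Sorba [RS], Briot and Ragoucy [BR] presented $U(\mathfrak{gl}_N,e)$ by the RTT relation when all Jordan blocks of $e$ have the same size. They proposed the construction of R-matrices for general W-algebras. The main results since then are these.

- Brundan and Kleshchev [BK] presented all finite W-algebras of type A as truncated shifted Yangians.
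- Premet proved a PBW theorem in general [P1] and found the relations for minimal nilpotent elements [P2]. For a given orbit, a presentation can be computed by searching for invariants in a quotient of $U(\mathfrak g)$ [GRU].
- Ragoucy [Ra] and Brown [Br1] treated equal Jordan blocks in types B, C, D. De Sole, Kac and Valeri [DKV] constructed, for any $e$, a Lax operator attached to the longest blocks. Brown [Br2] constructed further invariants for even $e$.
- Lu, Peng, Tappeiner, Topley and Wang [LPTTW] obtained presentations for even $e$ in types B and C, and for two Jordan blocks in type D. They left the other even cases in type D conjectural, and posed the remaining classical cases as an open question.

### New results

Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ and a nondegenerate invariant form on $\mathfrak g$, with dual bases $x_\alpha,x^\alpha$. *Weight* means eigenvalue of $h$. Subscripts $1,2,3$ denote tensor factors, $P$ is the flip, and $Z_{21}=PZP$.

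Let $\mathfrak g$ be simple and let $V$ be any nontrivial irreducible finite-dimensional module. Put $\Omega=\sum x^\alpha\otimes x_\alpha\in\operatorname{End}(V\otimes V)$. Write $\operatorname{End}(V\otimes V)_{<0}$ for the span of the operators of negative total weight. Let $\mathcal X$ be the algebra generated by the coordinates of three matrices
$$X\in e+\mathfrak{sl}(V)^f\otimes\mathcal X,\qquad \mathcal R\in1+\operatorname{End}(V\otimes V)_{<0}\otimes\mathcal X,\qquad \Theta\in\Omega+\operatorname{End}(V\otimes V)_{<0}\otimes\mathcal X .$$
With $Y:=\mathcal RX_1\mathcal R_{21}+\Theta$, the relations are
$$\mathcal R\mathcal R_{21}=1,\qquad[f_1,Y-X_1]=0,\qquad[Y,X_2]=0,\qquad[\Theta,Y+X_2]=0.\tag{1}$$

**Theorem A.** *For every simple $\mathfrak g$ and every nilpotent $e$, we have $\mathcal X\cong U(\mathfrak g,e)$. The ordered monomials in the coordinates of the orthogonal projection of $X-e$ to $\mathfrak g^f$ form a basis.*

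*There is a homomorphism $\Delta:\mathcal X\to\operatorname{End}V\otimes\mathcal X$ with $(\mathrm{id}\otimes\Delta)X=Y$, and $\check{\mathcal R}=\mathcal RP$ satisfies the dynamical braid relation*
$$\Delta_3(\check{\mathcal R}_{12})\,\check{\mathcal R}_{23}\,\Delta_3(\check{\mathcal R}_{12})=\check{\mathcal R}_{23}\,\Delta_3(\check{\mathcal R}_{12})\,\check{\mathcal R}_{23}.$$

For the second theorem, let $\mathfrak g=\mathfrak{so}_N$ with $N\ge3$ and $\varepsilon=1$, or $\mathfrak g=\mathfrak{sp}_N$ with $\varepsilon=-1$. Let $\lambda_1\le\dots\le\lambda_n$ be the Jordan block sizes of $e$. Divide $n\times n$ matrices into blocks according to the values of $\lambda_i$. Choose an invertible block diagonal matrix $J$ whose block for the value $p$ satisfies $J_p^t=(-1)^{p-1}\varepsilon J_p$. Put
$$\Lambda(u)=J\operatorname{diag}(u^{\lambda_i}),\qquad\kappa=\sum_i\mathsf e_i\otimes\mathsf e_i\in\mathbb C^n\otimes\mathbb C^n,\qquad K=\kappa\kappa^t .$$
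For $Z=\sum Z_{ik,jl}\,E_{ij}\otimes E_{kl}$ depending on $u,v$, put $Z^\sharp(u,v)=PZ(v,u)P$.

Let $\mathcal Y$ be generated by the coefficients of an $n\times n$ polynomial matrix $L(u)-\Lambda(u)$ and of three $n^2\times n^2$ polynomial matrices $a,b,d$ in $u,v$, with total degrees
$$\begin{aligned}\deg(L-\Lambda)_{ij}&<\min(\lambda_i,\lambda_j),\\ \deg a_{ik,jl}&<\min(\lambda_i,\lambda_k)-\max(\lambda_j,\lambda_l),\\ \deg b_{ik,jl}&<\min(\lambda_j,\lambda_k)-\max(\lambda_i,\lambda_l),\\ \deg d_{ik,jl}&<\min(\lambda_j,\lambda_l)-\max(\lambda_i,\lambda_k).\end{aligned}\tag{2}$$
An entry is zero if its bound is not positive. Set
$$A=1-\frac P{u-v}+a,\qquad B=1+\frac K{u+v}+b,\qquad C=B^\sharp,\qquad D=1-\frac P{u-v}+d .$$
The relations of $\mathcal Y$, read after clearing denominators, are
$$A\,L_1(u)\,B\,L_2(v)=L_2(v)\,C\,L_1(u)\,D,\tag{3}$$
$$A(u,-u)L_1(u)\kappa=-\Big(\varepsilon+\frac1{2u}\Big)L_2(-u)\kappa.\tag{4}$$

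**Theorem B.** *For every nilpotent $e$ in $\mathfrak{so}_N$ or $\mathfrak{sp}_N$, we have $\mathcal Y\cong U(\mathfrak g,e)$. A set of PBW generators consists of the coefficients of $u^r$, $0\le r<\lambda_i$, in $L_{ij}$, where either $i<j$, or $i=j$ and $(-1)^r=-\varepsilon$.*

To my knowledge, Theorem A is the first presentation given by closed formulas for all pairs $(\mathfrak g,e)$. It supplies R-matrices, of dynamical type, for all the finite W-algebras. Theorem B settles the presentation problem in types B, C, D. It does so in R-matrix form, and we do not compare $\mathcal Y$ with the Drinfeld-type algebras of [LPTTW].

The generators $\mathcal R,\Theta$ and $a,b,d$ are auxiliary: the proofs eliminate them degree by degree. For equal Jordan blocks $a=b=d=0$, and (3) is the reflection equation.

### Sources of the methods

We use translation bimodules [Gi, Go] and Drinfeld–Sokolov gauge fixing, the latter over a noncommutative ring. Kalmykov [Ka] and Kalmykov–Li [KL] studied the tensor structure of translation for principal and subregular elements of $\mathfrak{gl}_N$. Quasideterminants acting on a completed Rees module come from [DKV]. Relations of the shape (3) with numerical coefficients are due to Freidel and Maillet [FM].

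## 2. Whittaker bases

Let $\mathfrak g(j)$ be the weight spaces of $\mathfrak g$. Put $\chi=(e,\cdot)$, $\mathfrak m=\bigoplus_{j\le-2}\mathfrak g(j)$ and $\mathfrak n=\bigoplus_{j\le-1}\mathfrak g(j)$, and define
$$Q=U(\mathfrak g)\big/U(\mathfrak g)\{\xi-\chi(\xi):\xi\in\mathfrak m\},\qquad W=U(\mathfrak g,e)=Q^{\operatorname{ad}\mathfrak n}.$$
Then $Q$ is a $(U(\mathfrak g),W)$-bimodule. The Kazhdan filtration $F_\bullet$ gives $\mathfrak g(j)$ degree $j+2$. Let $\mathcal S=e+\mathfrak g^f$ and $\mathsf N=\exp\mathfrak n$.

We use the following results of Gan and Ginzburg [GG]. The action map $\mathsf N\times\mathcal S\to e+\bigoplus_{j\le1}\mathfrak g(j)$ is an isomorphism, and
$$\operatorname{gr}Q=\mathbb C[\mathsf N\times\mathcal S],\qquad\operatorname{gr}W=\mathbb C[\mathcal S].$$
Moreover $F_{-1}Q=0$ and $F_0Q=F_1W=\mathbb C$.

We also use an elementary fact about finite-dimensional $\mathfrak{sl}_2$-modules:

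$(*)$ *$\ker f\cap\operatorname{im}e=0$, and $e$ is injective on vectors of negative weight.*

Let $M$ be a finite-dimensional $\mathfrak g$-module with a basis $m_i$ of weights $\mu_i$. Filter $M\otimes Q$ by giving $m_i$ degree $\mu_i$. Put $M_W=(M\otimes Q)^{\mathfrak n}$, where $\mathfrak n$ acts on $Q$ by $\operatorname{ad}$. A *Whittaker basis* is a family
$$\varphi_j=\sum_im_i\otimes U_{ij}\in M_W,\qquad U_{ij}\in F_{\mu_j-\mu_i}Q,\qquad U_{ij}=\delta_{ij}\ \text{ if }\mu_i=\mu_j .$$

The next lemma is known in substance [Gi, Go].

**Lemma 1.**

(a) *Whittaker bases exist, and each satisfies $F_kM_W=\bigoplus_j\varphi_jF_{k-\mu_j}W$.*

(b) *Each $\varphi\in M_W$ defines a $\mathfrak g$-map $\tilde\varphi:Q\to M\otimes Q$, $y\mapsto y\varphi$. This makes $M_W$ a $W$-bimodule. The map*
$$M'_W\otimes_WM_W\to(M'\otimes M)_W,\qquad\psi\otimes\varphi\mapsto(1\otimes\tilde\varphi)\psi,$$
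*takes a product of Whittaker bases to a Whittaker basis, and so is an isomorphism.*

*Proof.* (a) The module $\operatorname{gr}(M\otimes Q)$ is a sum of copies of $\mathbb C[\mathsf N]$. So its first $\mathfrak n$-cohomology vanishes, and restriction to $\mathcal S$ identifies its invariants with $M\otimes\mathbb C[\mathcal S]$. The filtration is bounded below, so graded invariants lift by finitely many corrections. Hence $\operatorname{gr}M_W=M\otimes\mathbb C[\mathcal S]$, and lifts of the $m_j\otimes1$ form a Whittaker basis. The symbols of any Whittaker basis differ from the $m_j\otimes1$ by a unitriangular matrix, so they form a basis of $\operatorname{gr}M_W$.

(b) For $\xi\in\mathfrak m$, the element $\xi-\chi(\xi)$ acts on $Q$ as $\operatorname{ad}\xi$, so it kills $\varphi$. Thus $\tilde\varphi$ is well defined. It commutes with the $\mathfrak n$-actions because $\varphi$ is invariant. An element of $\mathfrak g(j)$ acts on $M$ with degree $j<j+2$. Therefore $\operatorname{gr}\tilde\varphi$ is multiplication by the symbol of $\varphi$, which gives the assertion about bases. ∎

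## 3. Proof of Theorem A

### The matrix $X$

The operator $x=\sum x^\alpha\otimes x_\alpha$ on $V\otimes Q$ has degree 2 and commutes with the actions of $\mathfrak g$, $\mathfrak n$ and $W$. Let $X$ be its matrix in a Whittaker basis, so that $x\varphi_j=\sum_i\varphi_iX_{ij}$. By Lemma 1, the component $X^{(k)}$ of weight $2-k$ has entries in $F_kW$. The symbol of $X$ at $s\in\mathcal S$ is $\bar U(s)^{-1}s\,\bar U(s)$, where $\bar U$ is the symbol of $U$. In particular $X=e+\sum_{k\ge1}X^{(k)}$.

Change the basis by $1+z$, where $z$ has weight $-k$ and entries in $F_kW$. The result is again a Whittaker basis. The component $X^{(k)}$ changes by $[e,z]$, and the earlier components do not change. Since $\mathfrak{gl}(V)=\mathfrak{gl}(V)^f\oplus[e,\mathfrak{gl}(V)]$, finitely many such steps give
$$X\in e+\mathfrak{gl}(V)^f\otimes W.$$

Now both $s$ and $\bar U^{-1}s\bar U$ lie in $e+\mathfrak{gl}(V)^f$. If $\bar U-1$ had a nonzero component $z$ of highest weight, then $f$ would centralize $[e,z]$, contradicting $(*)$. So the symbol of $X$ is the inclusion $\mathcal S\to\mathfrak{sl}(V)$.

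In particular $\operatorname{tr}X\in F_1W=\mathbb C$. Subtracting a scalar $c_0$ from $x$, we may assume $\operatorname{tr}X=0$.

### The relations

Define a homomorphism $\Delta$ by $w\varphi_j=\sum_i\varphi_i\Delta(w)_{ij}$. Use the basis $\varphi_j\otimes\varphi_l$ of $V_W\otimes_WV_W=(V\otimes V)_W$.

Since the maps $\tilde\varphi$ and $x$ commute with $\mathfrak g$, we have on $(V\otimes V\otimes Q)^{\mathfrak n}$
$$x\otimes1=\Omega_{12}+\Omega_{1Q}-c_0,\qquad1\otimes x=\Omega_{2Q}-c_0 .$$
The matrices of these operators are $Y:=(\mathrm{id}\otimes\Delta)X$ and $X_2$. As $\Delta$ is linear and unital, $[f_1,Y-X_1]=0$.

Let $\mathcal RP$ be the matrix of the flip and $\Theta$ the matrix of $\Omega_{12}$. Both operators have degree zero. Hence $\mathcal R-1$ and $\Theta-\Omega$ have only negative weights, and their components of weight $-k$ have entries in $F_kW$.

The flip is an involution and conjugates $\Omega_{2Q}$ to $\Omega_{1Q}$. This gives $\mathcal R\mathcal R_{21}=1$ and $Y=\mathcal RX_1\mathcal R_{21}+\Theta$. The last two relations in (1) are the identities
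$$[\Omega_{12}+\Omega_{1Q},\Omega_{2Q}]=0,\qquad[\Omega_{12},\Omega_{1Q}+\Omega_{2Q}]=0 .$$

The two adjacent flips of $(V^{\otimes3})_W$ have matrices $\Delta_3(\check{\mathcal R}_{12})$ and $\check{\mathcal R}_{23}$. This gives the braid relation.

### Completeness

Filter $\mathcal X$ by giving degree $k$ to the coordinates of $X$ of weight $2-k$ and to those of $\mathcal R,\Theta$ of weight $-k$. We have constructed a filtered homomorphism $\mathcal X\to W$. In $\operatorname{gr}\mathcal X$ the symbols satisfy (1) with $Y=\mathcal RX_1\mathcal R_{21}$, since $\Theta$ contributes to $Y$ only in lower degree. We now work in $\operatorname{gr}\mathcal X$.

Suppose $\mathcal R-1$ has a nonzero component $r$ of highest weight. The first relation gives $r_{21}=-r$, and the second gives $[f_1,[e_1,r]]=0$. Applying $(*)$ in the first factor yields $[e_1,r]=0$, and antisymmetry yields $[e_2,r]=0$. Since $r$ has negative total weight, this contradicts $(*)$. So $\mathcal R=1$, and the third relation says that the entries of $X$ commute.

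Write $X=e+Z$. Suppose $\Theta-\Omega$ has a nonzero component $\theta$ of highest weight. By the fourth relation, $[e_1+e_2,\theta]$ is a weight component of $[\Omega,Z_1+Z_2]$. The latter commutes with $f_1+f_2$, which again contradicts $(*)$. So $\Theta=\Omega$ and $[\Omega,Z_1+Z_2]=0$.

An element of $\mathfrak{sl}(V)$ that stabilizes $\Omega$ normalizes $\mathfrak g$, as one sees by projecting the first factor to $\mathfrak{sl}(V)/\mathfrak g$. It then lies in $\mathfrak g$, because derivations of $\mathfrak g$ are inner and $V$ is irreducible. Thus $Z\in\mathfrak g^f\otimes\operatorname{gr}\mathcal X$.

We obtain a surjection $\mathbb C[\mathcal S]\to\operatorname{gr}\mathcal X$ whose composite with $\operatorname{gr}\mathcal X\to\operatorname{gr}W=\mathbb C[\mathcal S]$ is the identity. Both maps are therefore isomorphisms, which proves Theorem A. ∎

## 4. The Lax matrix in types B, C, D

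The proof of Theorem B has three stages. Here we construct an operator solution $T$ of the reflection equation, and gauge it to a matrix $L$ that preserves $W$. In §5 we find the relations satisfied by $L$. In §6 we show that they are complete.

### 4.1. An algebra of operators

Put
$$\mathbf Q=\prod_{k\ge0}(F_kQ)t^k,\qquad\mathbf W=\prod_{k\ge0}(F_kW)t^k,\qquad\hbar=t^2 .$$
Let $\xi\in\mathfrak g(j)$ act on $\mathbf Q$ as $t^{j+2}\xi$. The commutator of two such operators is $\hbar$ times the operator of their Lie bracket.

Fix a large integer $\nu$. Give $\mathbf Q$ the complete decreasing filtration whose $r$-th term is the closed span of the spaces $(F_kQ)t^{k+i}$ with $i\ge0$ and $k+\nu i\ge r$. Let $\mathcal A_r$ be the set of right $\mathbf W$-linear operators that raise this filtration by at least $r$. Then $\mathcal A=\mathcal A_0$ is a complete filtered algebra.

Write $\equiv$ for congruence modulo $\mathcal A_1$. In $\mathbf Q$ and $\mathbf W$ it means equality of the coefficients of $t^0$. We have
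$$\hbar\equiv0,\qquad\xi\equiv\chi(\xi)\quad(\xi\in\mathfrak g).$$
Indeed, $\xi\in\mathfrak g(j)$ raises the filtration by $j+2$ if $j\ge-1$. If $j\le-2$, then $\xi-\chi(\xi)$ acts through $\operatorname{ad}\xi$ and raises it by $j+2\nu>0$.

The set $\mathcal B=\{y\in\mathcal A:y\cdot1\in\mathbf W\}$ is a closed subalgebra. The map
$$\operatorname{ev}:\mathcal B\to\mathbf W,\qquad y\mapsto y\cdot1,$$
is a continuous homomorphism. Let $\mathcal I$ be its kernel.

Put $\mathbb K=\mathbb C[u^{\pm1},v^{\pm1},(u^2-v^2)^{-1}]$. A *matrix over $\mathcal A$* has entries in $\varprojlim(\mathcal A/\mathcal A_r)\otimes\mathbb K$, and similarly for $\mathcal B,\mathcal I,\mathbf Q,\mathbf W$. Conditions on the dependence on $u,v$, such as being polynomial, are imposed at each finite stage.

Call a function *negative* if it vanishes at $u=\infty$. Let $[\,\cdot\,]_+$ be the projection onto $\mathbb C[v^{\pm1}][u]$ along the negative functions. It preserves the grading of $\mathbb K$ by total degree.

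By *Kazhdan degree* we mean the grading in which $t$ has degree 1 and $u,v$ have degree 2. All factorizations below preserve homogeneity for this grading.

### 4.2. Normal forms

Let $Z\equiv\Lambda(u)$ be an $n\times n$ matrix, or let $Z\equiv\Lambda_1(u)$ be an $n^2\times n^2$ matrix. *Upper* and *lower* always refer to the block decomposition in the first tensor factor. Thus "strictly lower" means supported on $\lambda_i>\lambda_j$.

By completeness there is a unique block Gauss decomposition $Z=Z^-Z^0Z^+$, with $Z^-$ lower unitriangular, $Z^0$ diagonal and $Z^+$ upper unitriangular. The same holds if $Z\equiv1$. Call $Z$ *normal* if $Z^\pm-1$ are negative.

There is a unique factorization
$$Z=G\,Z^\natural H\tag{5}$$
in which $Z^\natural$ is normal and $G,H$ are lower and upper unitriangular polynomials in $u$. To obtain it, split $Z^\pm$ into polynomial and negative factors by induction on the distance from the diagonal. We have $G\equiv H\equiv1$. If $Z$ has no pole along $v=0$, then $G,H$ are polynomial in both variables.

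### 4.3. A Schur complement

Let $V$ be the natural module, with form $\langle\cdot,\cdot\rangle$, and use the form $\frac12\operatorname{tr}$ on $\mathfrak g$. Choose a weight basis $v_1,\dots,v_N$, with weights $\mu_i$, as follows. The first $n$ vectors are $v_i=e^{\lambda_i-1}z_i$, where $z_i$ is a lowest weight vector of weight $1-\lambda_i$; they span $\ker e$. The remaining $m=N-n$ vectors span $fV$.

The matrix $(\langle v_i,z_j\rangle)_{i,j\le n}$ is invertible, block diagonal, and has the symmetry required of $J$. So we may assume that it equals $J$.

Put $\Gamma_{ij}=\langle v_i,v_j\rangle$. Define $\xi_{ij}\in\mathfrak g$ by $\xi_{ij}z=v_i\langle z,v_j\rangle-v_j\langle v_i,z\rangle$. Then $\xi_{ji}=-\varepsilon\xi_{ij}$, and $(x,\xi_{ij})=\langle xv_i,v_j\rangle$ for $x\in\mathfrak g$. Define a matrix over $\mathcal A$ by
$$S_{ij}(u)=\Big(u+\frac{(\varepsilon-m)\hbar}2\Big)\Gamma_{ij}+\xi_{ij}\ \equiv\ \langle v_i,(u-e)v_j\rangle .$$
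This entry has Kazhdan degree $\mu_i+\mu_j+2$.

The determinant of the form $\langle\cdot,(u-e)\cdot\rangle$ on $fV$ is a monomial in $u$ and is nonzero at $u=0$. So it is a nonzero constant, and the lower right $m\times m$ corner of $S$ has a polynomial inverse. Let $\Psi$ be this inverse, padded with zeros to size $N\times N$. Let $\iota$ be the $N\times n$ inclusion matrix, and put
$$\Xi=(1-\Psi S)\iota,\qquad\tilde\Xi=\iota^t(1-S\Psi),\qquad T=\iota^tS\Xi .$$
These polynomial matrices are characterized by
$$\iota^t\Xi=1,\quad S\Xi=\iota T,\qquad\tilde\Xi\iota=1,\quad\tilde\Xi S=T\iota^t.\tag{6}$$
Since $(u-e)\sum_{k<p}u^ke^{p-1-k}z_j=u^pz_j$ for $p=\lambda_j$, we have $T\equiv\Lambda$.

From now on put $R=1-\hbar P/(u-v)$ and $R'=1+\hbar K/(u+v)$. Matrices in the first factor have argument $u$, and those in the second have argument $v$.

**Lemma 2.** *We have*
$$RT_1R'T_2=T_2R'T_1R.\tag{7}$$
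*There is an element $\gamma(u)\equiv-\varepsilon$ over $\mathcal B$, with $\operatorname{ev}\gamma=-\varepsilon-\hbar/2u$, such that at $v=-u$*
$$\kappa^tT_1R=\gamma\,\kappa^tT_2,\qquad RT_1\kappa=T_2\kappa\,\gamma.\tag{8}$$

*Proof.* The matrix $((u+\varepsilon\hbar/2)\Gamma_{ij}+\xi_{ij})$ satisfies the $N\times N$ version of (7). This is the evaluation homomorphism of the twisted Yangian [Mo, §§2.1, 2.15]. Hence $S$ satisfies (7) with $1+\hbar K/(u+v-m\hbar)$ in place of $R'$.

Since $K^2=NK$ in this size, $M=S^{-1}$ satisfies
$$RM_2R''M_1=M_1R''M_2R,\qquad R''=1-\frac{\hbar K}{u+v+n\hbar}.$$
The $(ik,jl)$ entry of this equation involves only entries of $M$ with indices among $i,j,k,l$. So the equation also holds for the corner $\iota^tM\iota=T^{-1}$. In size $n$ the inverse of $R''$ is $R'$, and inverting gives (7).

For $x\in\mathfrak g$, the entrywise commutator of the operator $x$ with $S$ is $\hbar(x^tS+Sx)$. From (6) and $\Psi S=1-\Xi\iota^t$ we get
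$$[x,\Xi]=\hbar\,(-\Psi x^t\iota T-x\Xi+\Xi\iota^tx\Xi).$$
Take $x=\xi_{jp}$, whose matrix entries are $x_{ab}=\delta_{aj}\Gamma_{bp}-\delta_{ap}\Gamma_{jb}$. With $\tau=\operatorname{tr}(\Psi\Gamma)$, this gives
$$\sum_p[\xi_{jp},\Xi_{pi}]=\hbar\big((m-\varepsilon)\Gamma\Xi+\varepsilon\,\iota\,\Xi^t\Gamma\Xi-\tau\,\iota T\big)_{ji}.$$
By the definition of $S$, the left side is also the $(j,i)$ entry of
$$\iota T+\varepsilon\big(\Xi^tS(-u)\big)^t+\hbar(m-\varepsilon)\Gamma\Xi .$$
Therefore
$$\big(\Xi(u)^tS(-u)\big)^t=\iota\big(\hbar\,\Xi^t\Gamma\Xi-\varepsilon(1+\hbar\tau)T\big).$$
By (6), it follows that $\Xi(u)^t=\tilde\Xi(-u)$ and that the left side equals $\iota T(-u)^t$. Also
$$2u\,\Xi^t\Gamma\Xi=\tilde\Xi(-u)\big(S(u)-S(-u)\big)\Xi(u)=T(u)-T(-u).$$
Substituting, and replacing $u$ by $-u$, we find
$$T(u)^t-\frac\hbar{2u}T(u)=\gamma(u)T(-u),\qquad\gamma(u)=-\varepsilon-\frac\hbar{2u}-\varepsilon\hbar\,\tau(-u).$$
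This is the first identity in (8). The polynomial $\tau$ has Kazhdan degree $-2$, so its coefficients kill $1\in\mathbf Q$. This gives $\operatorname{ev}\gamma$.

Finally, the residue of (7) at $v=-u$ is $RT_1\kappa\,\kappa^tT_2=T_2\kappa\,\gamma\,\kappa^tT_2$. Cancelling $\kappa^tT_2$ gives the second identity. ∎

### 4.4. Generators of $W$

Let $T=GLH$ be the factorization (5). The matrix $L=G^{-1}TH^{-1}$ is polynomial, and $L_{ij}$ has Kazhdan degree $\lambda_i+\lambda_j$.

**Lemma 3.** *The Gauss factors of $L$ are matrices over $\mathcal B$. The block of $\operatorname{ev}L^0$ for the value $p$ is $J_pu^p$ plus lower powers of $u$, and $\operatorname{ev}L$ satisfies the bound in (2). The symbols of the coefficients of $\operatorname{ev}L$ generate $\mathbb C[\mathcal S]$.*

*Proof.* At $t=1$, the matrix $S$ defines a map $V\otimes Q[u]\to V^*\otimes Q[u]$ of degree 2 that commutes with $\mathfrak n$ and $W$. Let $U,U'$ be the matrices of Whittaker bases for $V,V^*$, made homogeneous by powers of $t$. Lemma 1 gives
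$$SU=U'S_W$$
for a homogeneous polynomial matrix $S_W$ over $\mathbf W$, with $(S_W)_{ij}\equiv\langle v_i,(u-e)v_j\rangle$.

Form $\Xi_W$ and $T_W=G_WL_WH_W$ from $S_W$ as above. Multiplying by $\tilde\Xi$ on the left and by $\Xi_W$ on the right, and using (6), we get $LH'=G'L_W$, where
$$H'=H\iota^tU\Xi_WH_W^{-1},\qquad G'=G^{-1}\tilde\Xi U'\iota\,G_W .$$
These are polynomial matrices over $\mathbf Q$, congruent to 1. Their $(i,j)$ entries have Kazhdan degrees $\lambda_j-\lambda_i$ and $\lambda_i-\lambda_j$, respectively. Since $\mathbf Q$ has no negative degrees, $H'$ is upper unitriangular and $G'$ is lower unitriangular.

In the identity
$$L^0\,\big(L^+H'(L_W^+)^{-1}\big)=\big((L^-)^{-1}G'L_W^-\big)\,L_W^0 ,$$
the left side is upper triangular and the right side is lower triangular. So both bracketed matrices equal 1, and $L^0\cdot1=L_W^0$. Then $H'-1$ and $G'-1$ are both negative and polynomial, hence zero. Thus $L^\pm\cdot1=L_W^\pm$.

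The form of $L_W^0$ follows from homogeneity. The bound on $L_W-\Lambda$ then follows from normality.

Now pass to symbols and restrict to $s\in\mathcal S$. The matrix $\Gamma(u-s)$ is equivalent over $\mathbb C[\mathcal S][u]$ to $\operatorname{diag}(\bar L_W,1)$. So the cokernel of $\bar L_W$ is $V\otimes\mathbb C[\mathcal S]$, with $u$ acting as $s$.

Suppose a tangent vector $z\in\mathfrak g^f$ at $e$ annihilates all coefficients of $\bar L_W$. Then $e+\eta z$ and $e$ are conjugate over $\mathbb C[\eta]/(\eta^2)$. Hence $z\in[e,\mathfrak{gl}(V)]$, and $z=0$ by $(*)$. The coefficients therefore span the cotangent space at $e$. Being homogeneous, they generate $\mathbb C[\mathcal S]$. ∎

## 5. The exchange relation

### 5.1. Twisting the reflection equation

Apply (5) twice more:
$$RT_1R'=\mathbf G\mathbf L\mathbf H,\qquad R'T_1R=\mathbf G'\mathbf L'\mathbf H'.$$
By (7), the two left sides are conjugate by $T_2(v)$. This conjugation preserves triangularity, polynomiality in $u$, and negativity. Uniqueness in (5) gives
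$$\mathbf GT_2=T_2\mathbf G',\qquad\mathbf LT_2=T_2\mathbf L',\qquad\mathbf HT_2=T_2\mathbf H'.\tag{9}$$
Define matrices over $\mathcal A$ by
$$A=(\mathbf GG_2)^{-1}R\,(\mathbf GG_2)^\sharp,\qquad B=H_1(\mathbf G'^\sharp)^{-1}R'\,\mathbf H^{-1}G_2,$$
$$C=B^\sharp,\qquad D=(H_2\mathbf H')^\sharp R\,(H_2\mathbf H')^{-1}.$$
Using (9) and its image under $\sharp$, we obtain
$$AL_1B=G_2^{-1}\mathbf LG_2,\qquad CL_1D=H_2\mathbf L'H_2^{-1}.$$
Hence **$AL_1B$ and $CL_1D$ are normal**, and (9) gives
$$AL_1BL_2=L_2CL_1D.\tag{10}$$
The definitions also give
$$AA^\sharp=DD^\sharp=RR^\sharp=1-\hbar^2/(u-v)^2.\tag{11}$$

Put $a=A-R$, $b=B-R'$, $c=b^\sharp$ and $d=D-R$. All four are congruent to 0. Since $PZ^\sharp=ZP$ at $u=v$, the matrices $A$ and $D$ have the same residue there as $R$. So $a$ and $d$ are polynomial.

The matrix $(u+v)B$ is polynomial. Its value at $v=-u$ is $\hbar\,\beta(u)\beta'(u)$, where
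$$\beta=H_1(\mathbf G'^\sharp)^{-1}\kappa\big|_{v=-u},\qquad\beta'=\kappa^t\mathbf H^{-1}G_2\big|_{v=-u}.$$
Equations (8) and (9) give
$$\begin{aligned}A(u,-u)L_1(u)\beta(u)&=L_2(-u)P\beta(-u)\,\gamma(u),\\ \beta'(-u)PL_1(u)D(u,-u)&=\gamma(u)\,\beta'(u)L_2(-u).\end{aligned}\tag{12}$$
For example, the first left side is $G_2^{-1}\mathbf G^{-1}RT_1\kappa=L_2H_2\mathbf G'^{-1}\kappa\,\gamma$.

It remains to show that $a,b,d$ preserve $\mathbf W$ and satisfy (2) there, and that $\beta$ acts there as $\kappa$. The proof will use the normality of $AL_1B$ and $CL_1D$.

### 5.2. Supports

For a position $(ik,jl)$ and an integer $s\ge1$, put
$$x_s=\mathbf 1_{\lambda_i\ge s}-\mathbf 1_{\lambda_j\ge s},\qquad y_s=\mathbf 1_{\lambda_k\ge s}-\mathbf 1_{\lambda_l\ge s}.$$
A *type* is a pair of signs $\sigma=(\sigma_1,\sigma_2)$. The *$\sigma$-height* of the position is the sequence $(\sigma_1x_s+\sigma_2y_s)_s$. Let $\omega^\sigma$ be the number of its terms equal to 2. Heights add under matrix multiplication.

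Assign to $a,b,c,d$ the types $++,\ -+,\ +-,\ --$. The bounds for $a,b,d$ in (2) then read $\deg<\omega^\sigma$.

Let $\mathcal T^\sigma$ be the algebra of matrices supported on positions whose height has no negative term. Taking the height-zero part is a homomorphism on $\mathcal T^\sigma$. The matrices supported on $\omega^\sigma>0$ form an ideal $\mathcal N^\sigma\subset\mathcal T^\sigma$. They are strictly lower if $\sigma_1=+$ and strictly upper if $\sigma_1=-$. The definitions give:

**(T)** *The strictly lower part of a matrix in $\mathcal T^{-+}$ lies in $\mathcal N^{++}$, and the strictly upper part of a matrix in $\mathcal T^{++}$ lies in $\mathcal N^{-+}$. On the supports of these parts $y_s\ge|x_s|$ for all $s$, and $\omega^{++}$, respectively $\omega^{-+}$, equals $|\lambda_i-\lambda_j|$.*

Statement (T) and Lemmas 4 and 5 below remain true, with the same proofs, when the second sign is reversed throughout and $R,R'$ are interchanged.

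**Lemma 4.** *Let $Y\in\mathcal T^{++}$ and $Z\in\mathcal T^{-+}$ be congruent to 1. Let $M\equiv\Lambda$ be block diagonal, acting in the first factor. Then*
$$(YMZ)^-=Y^-\cdot\operatorname{Ad}(Y^0M)(Z^-),\qquad(YMZ)^+=\operatorname{Ad}(MZ^0)^{-1}(Y^+)\cdot Z^+ .$$

*Proof.* The Gauss factors of $Y$ and $Z$ lie in $\mathcal T^{++}$ and $\mathcal T^{-+}$, respectively. Put $Y'=Y^+-1$ and $Z'=M(Z^--1)M^{-1}$.

Consider a term of $Y'Z'$ with intermediate index $j$ in the first factor. Both of its factors have $|x_s|=1$ for $s=\lambda_j$, so both have $y_s=1$ by (T). Their product would have $y_s=2$, which is impossible. Thus $Y'Z'=0$. Using $s=\lambda_j+1$ gives $Z'Y'=0$.

So $Y^+$ commutes with $MZ^-M^{-1}$. Interchanging these two factors in $YMZ$ gives the formulas. ∎

Apply the lemma to $RT_1R'$, with $Y=RT_1^-$, $M=T^0$ and $Z=T_1^+R'$. By (T), the lower Gauss factor lies in $\mathcal T^{++}$ and has height-zero part $R^-$. Since $R^--1$ is negative, $\mathbf G$ lies in $\mathcal T^{++}$ and has height-zero part 1.

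In the same way $\mathbf H,\mathbf G',\mathbf H'$ lie in $\mathcal T^{-+},\mathcal T^{+-},\mathcal T^{--}$ and have height-zero part 1. The map $\sharp$ interchanges the two signs. We conclude:

**(S)** *Each of $a,b,c,d$ is supported on positions whose height, for its type, is nonnegative and nonzero. Viewed as $n\times n$ matrices, $\beta-\kappa$ is strictly upper and $\beta'-\kappa^t$ is strictly lower.*

### 5.3. Degrees

In this subsection "degree" means total degree in $u,v$. Call a matrix over $\mathbf W$

- *bounded* of type $\sigma$ if it lies in $\mathcal T^\sigma$ and each entry has degree $\le\omega^\sigma$;
- *small* of type $\sigma$ if it lies in $\mathcal N^\sigma$ and each entry has degree $<\omega^\sigma$.

On $\mathcal T^\sigma$ the function $\omega^\sigma$ is superadditive, because the terms of a height lie between 0 and 2. So the bounded matrices form an algebra, and the small ones form an ideal in it.

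Call a matrix over $\mathcal A$ *good* if it is a matrix over $\mathcal B$ whose image under $\operatorname{ev}$ is polynomial and small. This is a closed linear condition on each entry. All matrices over $\mathcal I$ are good.

**Lemma 5.** *Let $a^\circ\equiv0$ and $b^\circ\equiv0$ be good of types $++$ and $-+$. Put $\Phi=(R+a^\circ)L_1(R'+b^\circ)$. Then $[\Phi^--1]_+$ and $[\Phi^+-1]_+$ are good of types $++$ and $-+$.*

*Proof.* All the matrices involved are over $\mathcal B$, so we apply $\operatorname{ev}$ and work over $\mathbf W$. Use Lemma 4 with
$$Y=(R+a^\circ)L_1^-,\qquad M=L^0,\qquad Z=L_1^+(R'+b^\circ).$$
The matrices $Y,Z$ are bounded, and they agree with $RL_1^-$ and $L_1^+R'$ modulo small matrices. The same is then true of their Gauss factors. Each Gauss factor of $RL_1^-$ or $L_1^+R'$ is 1 plus a negative matrix of degree $\le-1$.

Small matrices of type $-+$ are strictly upper, so $Z^-=(L_1^+R')^-$. By Lemma 3, the entries of $\operatorname{Ad}(M)(Z^-)-1$ have degree $<\lambda_i-\lambda_j$. By (T), this matrix is small of type $++$.

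Lemma 4 now shows that $\Phi^-$ agrees with $(RL_1^-)^-$ modulo small matrices. So $[\Phi^--1]_+$ is small. It is polynomial because no pole along $v=0$ occurs. For $\Phi^+$, interchange the roles of $Y$ and $Z$. ∎

**Proposition 6.** *The matrices $a,b,c,d$ are good. The vectors $\beta-\kappa$ and $\beta'-\kappa^t$ have coefficients in $\mathcal I$.*

*Proof.* The conditions are closed, so it suffices to prove them modulo $\mathcal A_r$ for every $r$. They hold for $r=1$. Assume they hold for $r$, and write $\approx$ for coefficientwise congruence modulo $\mathcal I+\mathcal A_{r+1}$.

Write $a=a^\circ+\delta a$, with $a^\circ$ good and $\delta a$ over $\mathcal A_r$, both supported as in (S). Do the same for $b$ and $d$, and put $\delta c=(\delta b)^\sharp$.

By induction, $\hbar(\beta\beta'-K)\approx0$. So $b$ is polynomial up to $\approx$. Therefore all four of $\delta a,\delta b,\delta c,\delta d$ are polynomial up to $\approx$.

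*Step 1: linearization.* With $\Phi$ as in Lemma 5,
$$AL_1B-\Phi=\delta a\,\Lambda_1+\Lambda_1\delta b\pmod{\mathcal A_{r+1}}.$$
Modulo $\mathcal A_{r+1}$, the lower Gauss factors of $AL_1B$ and $\Phi$ therefore differ by the strictly lower part of $\delta a+\Lambda_1\delta b\,\Lambda_1^{-1}$. The upper factors differ by the strictly upper part of $\Lambda_1^{-1}\delta a\,\Lambda_1+\delta b$. Since $AL_1B$ is normal, Lemma 5 gives
$$\begin{aligned}\big[\operatorname{low}(\delta a+\Lambda_1\delta b\,\Lambda_1^{-1})\big]_+&\approx\text{a good matrix of type }{++},\\ \big[\operatorname{up}(\Lambda_1^{-1}\delta a\,\Lambda_1+\delta b)\big]_+&\approx\text{a good matrix of type }{-+}.\end{aligned}\tag{13}$$
Here low and up denote the strictly triangular parts. Normality of $CL_1D$ gives the same statements for $\delta c,\delta d$, with types $+-$ and $--$.

*Step 2: supports.* By (T), $\operatorname{low}(\delta b)\in\mathcal N^{++}$. So (13) gives $\delta a\approx0$ at positions with $\omega^{++}=0$ and $\lambda_i>\lambda_j$. The same reasoning applies to all four matrices. Each one, of type $\sigma$, is $\approx0$ at positions with
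$$\omega^\sigma=0,\qquad\sigma_1(\lambda_i-\lambda_j)>0.\tag{14}$$

The image under $\operatorname{ev}$ of $(R+a^\circ)(R+a^\circ)^\sharp-RR^\sharp$ lies in $\mathcal N^{++}$. Hence (11) gives $\delta a\approx-(\delta a)^\sharp$ wherever $\omega^{++}=0$. Likewise $\delta d\approx-(\delta d)^\sharp$ wherever $\omega^{--}=0$. Also $\delta c=(\delta b)^\sharp$.

So the inequality in (14) can be replaced by $\sigma_2(\lambda_k-\lambda_l)>0$. Every position allowed by (S) satisfies one of these two inequalities. Thus each of the four matrices is $\approx0$ wherever $\omega^\sigma=0$.

*Step 3: degrees.* Up to $\approx$, the matrix $\delta a$ is now strictly lower and $\delta b$ is strictly upper. So (13) says that each is $\approx$ a good matrix. The same holds for $\delta c$ and $\delta d$. Hence $a,b,c,d$ are good modulo $\mathcal A_{r+1}$.

*Step 4: residues.* Identify a vector $\sum z_{ik}\mathsf e_i\otimes\mathsf e_k$ with the matrix $z$. Then $\kappa$, $L_1z$ and $L_2Pz$ become $1$, $Lz$ and $(Lz)^t$.

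Write $\beta=\beta^\circ+\delta\beta$, where $\beta^\circ-\kappa$ is over $\mathcal I$ and $\delta\beta$ is a strictly upper polynomial matrix over $\mathcal A_r$. Take the $(i,k)$ entry of the first equation in (12), with $\lambda_i<\lambda_k$. Modulo $\mathcal A_{r+1}$, the only contribution of $\delta\beta$ is $u^{\lambda_i}(J\delta\beta)_{ik}$.

By Step 3, we may replace $a$ in the other terms by a good polynomial matrix. Those terms then have coefficients in $\mathcal B$. Their images under $\operatorname{ev}$ are of two kinds:

- $L_{ik}(\pm u)$ or $L_{ki}(\pm u)$, times a factor of degree $\le0$;
- $a_{ik,jl}(u,-u)L_{jl}(u)$, of degree less than $\lambda_i-\max(\lambda_j,\lambda_l)+\min(\lambda_j,\lambda_l)$.

All of them have degree $<\lambda_i$. Comparing the coefficients of $u^q$ for $q\ge\lambda_i$ gives $\delta\beta\approx0$.

For $\beta'$, use the $(j,l)$ entry of the second equation in (12), with $\lambda_j>\lambda_l$. The correction contributes $-\varepsilon(-u)^{\lambda_l}(\delta\beta'J)_{jl}$. The bounds on $L$ and $d$ show that all other terms have degree $<\lambda_l$ after applying $\operatorname{ev}$. So $\delta\beta'\approx0$, and the induction is complete. ∎

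## 6. Proof of Theorem B

Apply $\operatorname{ev}$ to (10) and to the first equation in (12). All coefficients are homogeneous, so we can set $t=1$. By Lemmas 2 and 3 and Proposition 6, we obtain matrices over $W$ that satisfy (2), (3) and (4). This defines a homomorphism $\mathcal Y\to W$.

By construction $L_{ij}$ has Kazhdan degree $\lambda_i+\lambda_j$. An entry of $a,b,d$ of type $\sigma$ has Kazhdan degree
$$\sigma_1(\lambda_i-\lambda_j)+\sigma_2(\lambda_k-\lambda_l).$$
Filter $\mathcal Y$ by assigning the corresponding degrees to the coefficients, with $u,v$ of degree 2. These degrees are positive, by (2). The homomorphism is filtered, and $\operatorname{gr}\mathcal Y\to\mathbb C[\mathcal S]$ is surjective by Lemma 3.

In $\operatorname{gr}\mathcal Y$ the terms $P/(u-v)$, $K/(u+v)$ and $1/2u$ drop out. So (3) becomes
$$(1+a)L_1(1+b)L_2=L_2(1+b^\sharp)L_1(1+d).$$
Suppose some coefficient of $a,b,d$ is nonzero in $\operatorname{gr}\mathcal Y$, and let $r$ be the least degree of such a coefficient. The part of the equation with coefficients of degree $r$ is
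$$[L_1,L_2]^{(r)}+a^{(r)}\Lambda_1\Lambda_2+\Lambda_1b^{(r)}\Lambda_2-\Lambda_2(b^{(r)})^\sharp\Lambda_1-\Lambda_1\Lambda_2d^{(r)}=0 .$$
At position $(ik,jl)$, the first term has degree $<\min(\lambda_i,\lambda_j)$ in $u$. The other four terms are divisible by $u^{\min(\lambda_i,\lambda_j)}$ and have pairwise disjoint supports. So each of them vanishes, which is a contradiction.

Thus $a=b=d=0$ in $\operatorname{gr}\mathcal Y$, and the coefficients of $L$ commute there. Relation (4) becomes
$$L_{ij}(u)=-\varepsilon L_{ji}(-u).$$
So $\operatorname{gr}\mathcal Y$ is commutative and is generated by the coefficients listed in Theorem B. Their number is
$$\tfrac12\Big(\sum_{i,j}\min(\lambda_i,\lambda_j)-\varepsilon\,\#\{i:\lambda_i\text{ odd}\}\Big),$$
which equals $\dim\mathfrak g^e=\dim\mathcal S$ [CM, §6.1].

A surjection from a commutative algebra on $\dim\mathcal S$ generators onto a polynomial ring in $\dim\mathcal S$ variables is an isomorphism, and the generators are then algebraically independent. Hence $\operatorname{gr}\mathcal Y\cong\operatorname{gr}W$, which proves Theorem B. ∎

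**Example.** Suppose $e$ has blocks of exactly two sizes, $p$ and $p+1$. Such an element is never even. By (2), the matrices $a,b,d$ do not depend on $u,v$. At the positions where they may be nonzero, comparing the terms of total degree $2p$ in (3) gives
$$a_{ik,jl}=-J_{ik}(J^{-1})_{lj},\qquad b_{ik,jl}=(J^{-1})_{il}J_{kj},\qquad d_{ik,jl}=(J^{-1})_{ki}J_{jl}.$$
For these orbits, (3) is therefore a quadratic relation with numerical matrices $A,B,C,D$.
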